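\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}_2}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Comb}{Comb}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}

\title{Near-linear hardness of chromatic number and clique:\\
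from exponent $3/4$ to exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how much a polynomial-time algorithm can save over the trivial
approximation factor $N$ for the chromatic number and the clique number of
an $N$-vertex graph. We combine the covering technique of Dinur and Kol
[CCC'13] and Bhangale, Harsha and Varma [CCC'15] with a new PCP test, and
prove the following for every constant $\gamma>0$.
\begin{enumerate}
\item Unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(2^{\polylog\, n})$, neither
quantity can be approximated within a factor of
$N/2^{(\log N)^{1/2+\gamma}}$. This improves the exponent $3/4+\gamma$ of
Khot and Ponnuswami [ICALP'06]. Up to $\gamma$, it matches the gap that Feige
exhibited for the Lov\'asz $\vartheta$-function.
\item Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\polylog\, n})$, graphs
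that are $2^{(\log N)^{\gamma}}$-colorable cannot be told apart in polynomial
time from graphs whose independent sets have fractional size at most
$2^{-(\log N)^{1-\gamma}}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

The chromatic number $\chi(G)$, the independence number $\alpha(G)$ and the
clique number of an $N$-vertex graph all lie between $1$ and $N$, so a factor
$N$ approximation is free. The algorithms of Halld\'orsson~\cite{Hal} and
Feige~\cite{Fei04} achieve the factor $O(N(\log\log N)^2/\log^3N)$.
H\aa stad~\cite{Has} ruled out the factor $N^{1-\eps}$ for clique, and Feige
and Kilian~\cite{FK} did so for chromatic number. Zuckerman~\cite{Zuc}
derandomized both reductions. What remains to be determined is the lower-order
term: for which functions $g$ is the factor $N/g(N)$ out of reach?

This question is studied under the assumption that $\mathrm{NP}$ has no
randomized quasi-polynomial time algorithms. Engebretsen and
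Holmerin~\cite{EH} proved hardness with $g=N^{O(1/\sqrt{\log\log N})}$.
Khot~\cite{Khot} obtained $g=2^{(\log N)^{1-\gamma}}$ for some small
$\gamma>0$. In 2006, Khot and Ponnuswami~\cite{KP} obtained
$g=2^{(\log N)^{3/4+\gamma}}$ for every $\gamma>0$, and we know of no later
improvement. The target they left open is $g=2^{O(\sqrt{\log N})}$. Feige
\cite{Fei97} had shown that the Lov\'asz $\vartheta$-function can be wrong by
a factor of $N/2^{O(\sqrt{\log N})}$. The exponent $1/2$ is also the limit of
the usual passage from PCPs to cliques, as we recall in
Section~\ref{sec:tech}.

A coloring has to account for every vertex. A hardness proof for $\chi$
therefore needs a family of proofs which, between them, satisfy every
constraint. Such families are the subject of \emph{covering complexity},
developed by Guruswami, H\aa stad and Sudan~\cite{GHS} and by Dinur and
Kol~\cite{DK}. Bhangale, Harsha and Varma~\cite{BHV} studied which predicates
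of fixed arity are hard to cover. We carry their method over to the question
above, where the arity must be almost as large as the logarithm of the proof
length.

\subsection{Our results}

Our main result gives one gap that serves all three graph parameters.

\begin{theorem}[Near-linear gap]\label{thm:main}
For every constant $\gamma>0$ there is a randomized reduction that maps a 3SAT
formula of size $n$, in time $2^{\polylog\, n}$, to a graph $G$ on $N\ge n$
vertices with the following properties.
\begin{itemize}
\item YES Case: If the formula is satisfiable, then
$\chi(G)\le 2^{(\log N)^{1/2+\gamma}}$ with probability $1$.
\item NO Case: If the formula is unsatisfiable, then
$\alpha(G)\le 2^{(\log N)^{1/2+\gamma}}$ with probability at least $3/4$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\gamma>0$. Unless $\mathrm{NP}\subseteq\mathrm{ZPTIME}(2^{\polylog\, n})$,
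no polynomial-time algorithm approximates the chromatic number, the
independence number or the clique number within a factor of
$N/2^{(\log N)^{1/2+\gamma}}$.
\end{corollary}

This reaches the target exponent up to an arbitrarily small additive constant.
We do not obtain $2^{O(\sqrt{\log N})}$ itself, and a gap to the known
algorithms remains.

Theorem~\ref{thm:main} is derived from the next result, which has far fewer
colors in the YES case and uses no randomness.

\begin{theorem}[Few colors versus small independent sets]\label{thm:det}
For every constant $\gamma\in(0,1)$ there is a deterministic reduction that
maps a 3SAT formula of size $n$, in time $2^{\polylog\, n}$, to a graph $G$ on
$N\ge n$ vertices with the following properties.
\begin{itemize}
\item YES Case: If the formula is satisfiable, then
$\chi(G)\le 2^{(\log N)^{\gamma}}$.
\item NO Case: If the formula is unsatisfiable, then
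$\alpha(G)\le N\cdot 2^{-(\log N)^{1-\gamma}}$.
\end{itemize}
\end{theorem}

The only deep results we use are the PCP Theorem and parallel repetition for
projection games.

\subsection{Techniques}\label{sec:tech}

Consider a verifier with $R$ random bits, $2^f$ accepting views per random
string, and soundness error $2^{-F}$. Its FGLSS graph~\cite{FGLSS} can be
amplified by a randomized graph product~\cite{BS,FK}. The result has about
$2^{RF/f}$ vertices and loses a factor $g=2^{O(R+f)}$. The verifier
of~\cite{KP} has $F\approx f^2$ and $R\approx f^3$, which gives the exponent
$3/4$. Since $F\le R$, this calculation can never give less than $1/2$. To
approach $1/2$ we need a verifier with
\[ f\le R^{\gamma}\qquad\text{and}\qquad F\ge R^{1-\gamma}. \]

Neither of the standard codes provides this. Long-code tests achieve an
excellent ratio $F/f$~\cite{ST09,Chan}, but their proofs have length at least
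exponential in the inverse of the soundness error. Hadamard codes are short
enough. However, a random quadratic form vanishes on a given $f$-dimensional
subspace with probability $2^{-O(f^2)}$, so linearity tests stop at
$F=O(f^2)$; see~\cite{ST09}.

\paragraph{Covering a linear system (Theorem~\ref{thm:lin}).}
As in~\cite{Khot,KP}, we start from a system of linear equations. A hard
linear system cannot be satisfiable, and yet we must color all vertices. We
resolve this with the idea that drives the tests of Bhangale, Harsha and
Varma~\cite{BHV}, who take it from Dinur and Kol~\cite{DK}. Every label is
duplicated, and the noise may touch only one of the copies. The honest
assignments that read different copies then never fail together. We use $M$
copies in place of two, so that \emph{each} equation is violated by at most
one of $M$ honest assignments. A product construction of Arora, Babai, Stern
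and Sweedyk~\cite{ABSS} drives this failure probability down much faster than
it shrinks the soundness gap. Afterwards one random honest assignment
satisfies all the equations seen by any given test with probability at least
$1/2$. We also follow \cite{BHV} and Holmerin~\cite{Hol} in proving soundness
for a single independent set, so that we never analyze several assignments
together.

\paragraph{The tree test (Theorem~\ref{thm:det}).}
The new ingredient is the code. Its coordinates are tuples of depth-$d$ trees
with equations on their branches. For $d=1$ it is essentially the Hadamard
encoding used in~\cite{Khot}. In a deeper tree, each variable carries further
equations, whose honest solution is scaled by the value of that variable. A
random tree can be assembled from $d+1$ conditionally independent
\emph{shares}, and the honest answer is a sum of one contribution per share.
The test draws $k$ candidates for each share, queries all $k^{d+1}$
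combinations, and checks that the answers have this additive form. This is the
query pattern of the graph and hypergraph tests of Samorodnitsky and
Trevisan~\cite{ST00,ST09}. It costs at most $(d+1)k$ free bits.

\paragraph{Decoupling the queries (Theorem~\ref{thm:dec}).}
In the NO case we show that the answers are nearly independent random bits.
As in H\aa stad and Wigderson~\cite{HW}, we single out one query and regard
each of the others as a function that misses one of its shares. It then
suffices to bound the correlation of one table with a product of such
functions. One Cauchy--Schwarz step, in the manner of Babai, Nisan and
Szegedy~\cite{BNS}, removes the top level of the trees. It leaves a product of
two copies of the table, which we expand in the Fourier basis of the bits at
the next level. Every Fourier component is small by parallel repetition. A
component of large degree is smaller still, because it is a table of the same
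kind on many shallower trees. The two bounds together close an induction on
the depth. The scheme was suggested by degree lowering in additive
combinatorics~\cite{PP}, and like that method it needs no inverse theorem for
the higher Gowers norms.

\subsection{Recent work on approximate coloring}

There has lately been much progress when the promised number of colors is a
constant. Fei, Minzer and Wang~\cite{FMW} established the hardness of
$4$-to-$1$ games with perfect completeness, which implies that $3$-colorable
graphs are hard to color with any constant number of colors. A preprint of
OpenAI~\cite{OAI} shows that it is hard even to find an independent set of
constant density in such graphs. Bhangale, Krishna Priya and
Rubin-Toles~\cite{BKR} ruled out $(\log N)^{\Omega(1)}$ colors for
$2$-colorable $3$-uniform hypergraphs. The gaps in these works are constant or
polylogarithmic. They are incomparable with ours, and we do not use them.

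\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation and states the results we quote.
Section~\ref{sec:lin} constructs the linear system.
Theorems~\ref{thm:det} and~\ref{thm:main} are proved in
Sections~\ref{sec:tree} and~\ref{sec:prod}. The decoupling theorem used in
Section~\ref{sec:tree} is proved in Section~\ref{sec:dec}.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and logarithms are to base $2$ unless marked
otherwise. In all reductions the size $n$ of the formula is assumed to be
sufficiently large, which can be arranged by padding.

\subsection{Covering linear systems}

\begin{definition}[Linear system]
A \emph{linear system of arity $a$} is a nonempty multiset $E$ of equations
over $\F$ of the form
\[ \lambda_1v_1+\dots+\lambda_av_a=b. \]
Each equation comes with an ordered list $v_1,\dots,v_a$ of $a$ distinct
variables, and we say that $v_p$ is \emph{at position $p$}. Coefficients
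$\lambda_p=0$ are allowed, but no equation may read $0=1$.
\end{definition}

\begin{definition}[Coverable and far]
A linear system is \emph{$\eps$-coverable} if there is a distribution over
assignments under which every single equation is violated with probability at
most $\eps$. It is \emph{$\theta$-far} if every assignment violates at least a
$\theta$ fraction of the equations.
\end{definition}

\subsection{Label Cover}

In a \emph{projection game}, a referee draws a pair of questions $(u,v)$ from a
finite distribution. He sends $u$ to the left player and $v$ to the right
player. Each question has a finite nonempty set of allowed answers, and each
pair has a map $\pi_{uv}$ from the answers for $u$ to the answers for $v$. The
players win if $\pi_{uv}$ sends the left answer to the right answer. The
\emph{value} of the game is the largest winning probability. It does not
increase if the players use randomness. In the game $\cG^m$ they receive $m$
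independent question pairs of $\cG$ at once and must win on all of them.

\begin{theorem}[Hardness of Label Cover~\cite{AS,ALMSS,Raz}]\label{thm:lc}
For every $\eta>0$ there are finite sets $\Sigma_U,\Sigma_V$ and a
polynomial-time reduction from 3SAT to projection games with left answers
$\Sigma_U$ and right answers $\Sigma_V$, in which $(u,v)$ is uniform in an
explicit multiset of edges. Satisfiable formulas give value $1$, and
unsatisfiable formulas give value at most $\eta$.
\end{theorem}

\begin{theorem}[Parallel repetition~\cite{Rao}]\label{thm:rao}
There is an absolute rational constant $c_0\in(0,1]$ such that if a projection
game $\cG$ has value at most $1-\zeta$, then $\cG^m$ has value at most
$2^{-c_0\zeta^2m}$ for all $m\ge1$.
\end{theorem}

\subsection{Discrepancy over product spaces}

Let $\rho,y_0,\dots,y_j$ be finitely supported random variables such that
$y_0,\dots,y_j$ are independent given $\rho$.

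\begin{definition}[Discrepancy]\label{def:disc}
For a real function $g$ of $(\rho,y_0,\dots,y_j)$, let
\[
\disc(g)=\E_\rho\ \max_{C_0,\dots,C_j}\
\Bigl|\E\Bigl[g\cdot\prod_{h=0}^jC_h\Bigm|\rho\Bigr]\Bigr|,
\]
where $C_h$ ranges over the $[-1,1]$-valued functions of $(y_0,\dots,y_j)$
that do not depend on $y_h$.
\end{definition}

The maximum is inside the expectation, so the functions $C_h$ may depend on
$\rho$. Directly from the definition,
\begin{equation}\label{eq:disc}
\disc(g+g')\le\disc(g)+\disc(g')\qquad\text{and}\qquad\disc(g)\le\E|g|.
\end{equation}

\section{Covering Hardness of Linear Systems}\label{sec:lin}

The goal of this section is the following theorem. Its point is that the
constant $8$ does not depend on $M$.

\begin{theorem}\label{thm:lin}
For every integer $M\ge2$ there is a constant $a_0$ and an algorithm that,
given $t\ge1$ and a 3SAT formula of size $n$, outputs in time $n^{O_M(t)}$ a
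linear system of arity $a_0t$ with the following properties.
\begin{itemize}
\item YES Case: If the formula is satisfiable, the system is
$M^{-t}$-coverable.
\item NO Case: If the formula is unsatisfiable, the system is $8^{-t}$-far.
\end{itemize}
\end{theorem}

We treat $t=1$ first. Apply Theorem~\ref{thm:lc} with $\eta=1/(2M)$. For each
left question $u$, label $\ell\in\Sigma_U$ and \emph{copy} $j\in[M]$, introduce
a variable $x_{u,\ell,j}$. For each right question $v$ and label
$h\in\Sigma_V$, introduce a variable $x_{v,h}$. The system $E_0$ has one
equation for each outcome of the following test.

\paragraph{Duplicate Label Test $\cT_1$}
\begin{enumerate}
\item Pick a uniform edge $(u,v)$, and let $\pi=\pi_{uv}$.
\item Pick independent uniform bits $c$, $(c_h)_{h\in\Sigma_V}$ and
$(c'_\ell)_{\ell\in\Sigma_U}$.
\item For each $\ell\in\Sigma_U$, pick an independent uniform copy
$j_\ell\in[M]$.
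\item Accept iff
\begin{equation}\label{eq:T1}
c\Bigl[1+\sum_hx_{v,h}\Bigr]
+\sum_hc_h\Bigl[x_{v,h}+\sum_{\ell\in\pi^{-1}(h)}\sum_{j=1}^Mx_{u,\ell,j}\Bigr]
+\sum_\ell c'_\ell\,x_{u,\ell,j_\ell}=0 .
\end{equation}
\end{enumerate}
The equation lists all $a_0=M|\Sigma_U|+|\Sigma_V|$ variables of $u$ and $v$.

\begin{lemma}[Completeness]\label{lem:c1}
If the game has value $1$, there are assignments $\sigma_1,\dots,\sigma_M$ such
that each equation of $E_0$ is violated by at most one of them.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a labeling that satisfies every edge. The assignment
$\sigma_j$ sets the variables $x_{u,\Lambda(u),j}$ and $x_{v,\Lambda(v)}$ to
$1$ and all others to $0$. All the square brackets in~\eqref{eq:T1} vanish.
The last sum vanishes unless $j=j_{\Lambda(u)}$.
\end{proof}

A single edge can always be satisfied and $M\ge2$. The same argument therefore
shows, in both cases, that no equation of $E_0$ reads $0=1$.

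\begin{lemma}[Soundness]\label{lem:s1}
If the game has value at most $1/(2M)$, then $E_0$ is $1/8$-far.
\end{lemma}

\begin{proof}
Fix an assignment. Let $A_u$ be the set of labels $\ell$ with $x_{u,\ell,j}=1$
for some $j$, and let $B_v=\{h:x_{v,h}=1\}$. Call an edge \emph{tame} if all
its square brackets vanish and $|A_u|\le M$.

If some bracket is nonzero, the test rejects on this edge with probability
$1/2$. If $|A_u|>M$, then with probability at least $1-(1-1/M)^M\ge1/2$ some
$x_{u,\ell,j_\ell}$ equals $1$, and in that event the test rejects with
probability $1/2$. So the test rejects with probability at least $1/4$ on each
edge that is not tame.

On a tame edge, $B_v$ is nonempty and $B_v\subseteq\pi(A_u)$. Label each $v$ by
a fixed element of $B_v$ and each $u$ by a uniform element of $A_u$, using any
label when the set is empty. Each tame edge is satisfied with probability at
least $1/M$. Hence at most half of the edges are tame.
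\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
We use the product of~\cite{ABSS}. Write an equation $e\in E_0$ as
$\lambda_e(x)=b_e$. For each sequence $\be$ of fewer than $t$ equations of
$E_0$, take a fresh copy $x^{\be}$ of all the variables. Define affine forms by
\[
Y_\emptyset=1,\qquad Y_{\be e}=\lambda_e(x^{\be})+b_e\,Y_{\be}.
\]
The system $E$ consists of the equations $Y_{\be}=0$ for $\be\in E_0^t$. Such
an equation lists $a_0$ variables from each of $t$ different copies. The form
$Y_{\be e}$ is nonconstant unless $e$ reads $0=0$, in which case it is zero. So
no equation of $E$ reads $0=1$.

In the NO case, fix an assignment. If $Y_{\be}=1$, then $Y_{\be e}=1$ exactly
when $x^{\be}$ violates $e$. By Lemma~\ref{lem:s1} this holds for at least
$1/8$ of the equations $e$. Thus $Y_{\be}=1$ for at least an $8^{-t}$ fraction
of $\be\in E_0^t$.

In the YES case, pick $j_1,\dots,j_t\in[M]$ independently and uniformly. By
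induction on the length $i$ of $\be$, set
$x^{\be}=Y_{\be}\cdot\sigma_{j_{i+1}}$. Then $Y_{\be e}=1$ iff $Y_{\be}=1$ and
$\sigma_{j_{i+1}}$ violates $e$. So the equation indexed by $(e_1,\dots,e_t)$
fails iff $\sigma_{j_i}$ violates $e_i$ for all $i$. By Lemma~\ref{lem:c1} this
has probability at most $M^{-t}$.
\end{proof}

\section{Hardness of Coloring with Few Colors}\label{sec:tree}

In this section we prove Theorem~\ref{thm:det}. Fix a linear system $E$ of
arity $a$ and a rational number $\theta\in(0,1]$. With $c_0$ as in
Theorem~\ref{thm:rao}, put
\begin{equation}\label{eq:par}
\kappa=c_0(\theta/a)^2,\qquad \delta=(\kappa/16)^2,\qquad
r=\lceil32/\kappa\rceil\cdot\lceil\log(16/\kappa)\rceil .
\end{equation}

\subsection{Trees and folding}

The set $T_j$ of \emph{trees of depth $j$} is defined by
\[
T_0=\F,\qquad T_j=\F\times\bigl(E\times T_{j-1}^{\,a}\bigr)^r .
\]
Thus every node carries a bit, and every internal node has $r$ \emph{slots}. A
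slot holds an equation and has $a$ children, one for each position of that
equation. Copies of an equation in the multiset $E$ count as different
elements. A \emph{forest} is an element of $T_j^w$ for some $w$. If $z$ is a
vector over $\F$ indexed by the nodes, then $x+z$ denotes the forest $x$ with
$z$ added to its bits. We write $1_\nu$ for the indicator vector of a node
$\nu$.

An assignment $\sigma$ gives each node a weight in $\F$. Roots have weight $1$.
The child at position $p$ of a slot has the weight of its parent multiplied by
$\sigma(v_p)$, where $v_p$ is the variable at that position. The honest value
of a forest is
\[
\val_\sigma(x)=\sum_{\text{nodes }\nu}\mathrm{weight}(\nu)\cdot\mathrm{bit}(\nu).
\]

Consider a slot of a node $\nu$, with equation $\sum_p\lambda_pv_p=b$ and
children $\nu_1,\dots,\nu_a$. The \emph{relation} of this slot is the vector
$b1_\nu+\sum_p\lambda_p1_{\nu_p}$.

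\begin{definition}[Folded]
A real function $\Phi$ on $T_j^w$ is \emph{invariant} if $\Phi(x+z)=\Phi(x)$ for
every forest $x$ and every relation $z$ of $x$. It is \emph{folded} if it is
invariant and changes sign whenever the bit at any one root is flipped.
\end{definition}

Let $K_x$ be the span of the relations of $x$ together with the indicators of
the roots. It depends only on the equations in $x$, so the sets $x+K_x$
partition $T_j^w$.

\begin{claim}\label{clm:psi}
There is a linear map $\psi_x:K_x\to\F$ that is $0$ on every relation and $1$
on every root indicator. If $\sigma$ satisfies all equations in $x$, then
$\val_\sigma(x+z)=\val_\sigma(x)+\psi_x(z)$ for all $z\in K_x$.
\end{claim}

\begin{proof}
Take a nonempty set of slots with nonzero relations, and a deepest slot in it.
Since no equation reads $0=1$, its relation contains one of its children. No
other relation in the set contains that child. So the nonzero relations and
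the root indicators are linearly independent, and $\psi_x$ exists. Adding the
relation of a slot of $\nu$ changes $\val_\sigma$ by
$\mathrm{weight}(\nu)\cdot(b+\sum_p\lambda_p\sigma(v_p))=0$. Flipping a root
changes it by $1$.
\end{proof}

Hence $\Phi$ is folded iff $\Phi(x+z)=(-1)^{\psi_x(z)}\Phi(x)$ for all $x$ and
all $z\in K_x$. A folded function can be prescribed freely at one point of
each class $x+K_x$.

\subsection{Splitting a tree into shares}

We generate a random tree of depth $j$ from a \emph{seed} $\rho$ and
\emph{shares} $y_0,\dots,y_j$ that are independent given $\rho$. The tree is
denoted by $\Comb(\rho;y_0,\dots,y_j)$. For $j=0$ the seed is empty, $y_0$ is a
uniform bit, and the tree is $y_0$. For $j\ge1$ we proceed as follows, making
all choices independently except as stated.

\begin{enumerate}
\item The seed is $\rho=(v_i,\rho_i)_{i\in[r]}$. Here $v_i$ is the variable at a
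uniform position of a uniform equation, and $\rho_i$ is a seed of depth $j-1$.
\item For $h<j$, the share $y_h$ is $(y_{h,i})_{i\in[r]}$, where $y_{h,i}$ is an
$h$-th share for the seed $\rho_i$.
\item The last share $y_j$ consists of a uniform bit $c$ and, for each
$i\in[r]$,
\begin{enumerate}
\item a uniform pair $(e_i,p_i)\in E\times[a]$, conditioned on $v_i$ being at
position $p_i$ of $e_i$,
\item a uniform bit $\mu_i$, called the \emph{mask}, and
\item $a-1$ uniform trees in $T_{j-1}$, called the \emph{decoys}.
\end{enumerate}
\item The tree has the bit $c$ at its root and the equation $e_i$ in slot $i$.
At position $p_i$ of this slot we attach
$\Comb(\rho_i;y_{0,i},\dots,y_{j-1,i})$, with $\mu_i$ added to its root bit. At
the other positions we attach the decoys.
\end{enumerate}
A forest of $w$ trees is generated from $w$ independent copies of this
experiment. Its seed and its shares are the corresponding $w$-tuples.

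\begin{claim}\label{clm:split}
The forest $\Comb(\rho;y_0,\dots,y_j)$ is uniform in $T_j^w$. For every
assignment $\sigma$ there are $\F$-valued functions $g_0,\dots,g_j$ with
\[
\val_\sigma(\Comb(\rho;y_0,\dots,y_j))=\sum_{h=0}^jg_h(\rho,y_h).
\]
\end{claim}

\begin{proof}
It is enough to treat one tree, and we use induction on $j$. The case $j=0$ is
clear. For $j\ge1$, the pairs $(e_i,p_i)$ are uniform. Given these pairs, the
root bit and all attached subtrees are independent and uniform. This proves
the first statement. The value of the tree is
\[
\sum_{i}\sigma(v_i)\,\val_\sigma\bigl(\Comb(\rho_i;y_{0,i},\dots,y_{j-1,i})\bigr)
\]
plus the contributions of $c$, the masks and the decoys. Those contributions
depend only on $y_j$. The displayed sum has the required form by induction.
\end{proof}

For a function $\Phi$ on $T_j^w$, we write $\disc(\Phi)$ for the discrepancy of
$\Phi(\Comb(\rho;y_0,\dots,y_j))$. By the two claims above, the honest table
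$(-1)^{\val_\sigma}$ has discrepancy $1$, and it obeys the folding rule wherever
$\sigma$ satisfies the equations. The following theorem says that nothing like
it exists in the NO case. We prove it in Section~\ref{sec:dec}.

\begin{theorem}[Decoupling]\label{thm:dec}
Suppose that $E$ is $\theta$-far. Then for all $j,w\ge0$, every folded function
$\Phi:T_j^w\to[-1,1]$ satisfies $\disc(\Phi)\le\delta^w$.
\end{theorem}

\subsection{The test and its graph}

Fix integers $d\ge1$ and $k\ge2$, and let $q=k^{d+1}$. A \emph{proof} consists
of a folded table $\Pi_{\bi}:T_d^q\to\{\pm1\}$ for each
$\bi=(i_0,\dots,i_d)\in[k]^{d+1}$. Let $\cA$ be the linear space of
\emph{additive arrays}, that is, of maps $A:[k]^{d+1}\to\F$ of the form
$A(\bi)=A_0(i_0)+\dots+A_d(i_d)$. Its dimension $f$ is at most $(d+1)k$.

\paragraph{Tree Test $\cT_2$}
\begin{enumerate}
\item Pick a seed $\rho$ for a forest of $q$ trees of depth $d$.
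\item For each $h\in\{0,\dots,d\}$, pick $k$ independent $h$-th shares
$y_h^{1},\dots,y_h^{k}$ for this seed.
\item For each $\bi\in[k]^{d+1}$, let
$x_{\bi}=\Comb(\rho;y_0^{i_0},\dots,y_d^{i_d})$.
\item Accept iff there is $A\in\cA$ with $\Pi_{\bi}(x_{\bi})=(-1)^{A(\bi)}$ for
all $\bi$.
\end{enumerate}

An \emph{outcome} $\tau$ is a possible value of the seed and all the shares.
Let $L$ be an integer such that every outcome has probability at least
$2^{-L}$. The graph $G$ has $\lceil2^L\Pr[\tau]\rceil$ vertices of \emph{type}
$(\tau,A)$ for each outcome $\tau$ and each $A\in\cA$. Its number of vertices
$N$ therefore satisfies
\begin{equation}\label{eq:N}
2^{L+f}\le N\le2^{L+f+1}.
\end{equation}
Vertices of types $(\tau,A)$ and $(\tau',A')$, with queries $x_{\bi}$ and
$x'_{\bi}$, are adjacent if for some $\bi$ and some $z\in K_{x_{\bi}}$ we have
\begin{equation}\label{eq:edge}
x'_{\bi}=x_{\bi}+z\qquad\text{and}\qquad
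A'(\bi)\ne A(\bi)+\psi_{x_{\bi}}(z).
\end{equation}
This condition is symmetric and creates no loops.

\begin{lemma}[Completeness]\label{lem:c2}
Suppose that $E$ is $\eps$-coverable and that the queries of each outcome
contain at most $1/(2\eps)$ equations in total. Then $\chi(G)\le(L+1)2^f$.
\end{lemma}

\begin{proof}
Say that $\sigma$ \emph{covers} an outcome if it satisfies all equations in its
queries. By a union bound, a random $\sigma$ from the covering distribution
covers any given outcome with probability at least $1/2$. There are at most
$2^L$ outcomes, so some list of $L+1$ assignments covers all of them.

Consider a vertex of type $(\tau,A)$, and let $\sigma$ be the first assignment
in the list that covers $\tau$. By Claim~\ref{clm:split}, the array
$B(\bi)=A(\bi)+\val_\sigma(x_{\bi})$ is additive. Give the vertex the color
$(\sigma,B)$. Suppose that two vertices have the same color and that
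$x'_{\bi}=x_{\bi}+z$ with $z\in K_{x_{\bi}}$. By Claim~\ref{clm:psi},
\[
A'(\bi)+A(\bi)=\val_\sigma(x'_{\bi})+\val_\sigma(x_{\bi})=\psi_{x_{\bi}}(z).
\]
So \eqref{eq:edge} fails, and the coloring is proper.
\end{proof}

\begin{lemma}[Soundness]\label{lem:s2}
If $E$ is $\theta$-far, then $\alpha(G)\le2^{2-q}N$.
\end{lemma}

\begin{proof}
We first bound the acceptance probability of a proof. View the elements of the
dual space $\cA^\perp$ as subsets of $[k]^{d+1}$. Then
\[
\Pr[\cT_2\text{ accepts}]
=2^{f-q}\sum_{S\in\cA^\perp}\E\prod_{\bi\in S}\Pi_{\bi}(x_{\bi}).
\]
Let $S$ be nonempty and pick $\bi^*\in S$. Condition on $\rho$ and on all
shares other than $y_0^{i^*_0},\dots,y_d^{i^*_d}$. Every other $\bi\in S$ has
$i_h\ne i^*_h$ for some $h$, and then $x_{\bi}$ does not depend on
$y_h^{i^*_h}$. Choose one such $h$ for each $\bi$, and collect the
corresponding factors into a function $C_h$. This shows that the term of $S$
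has absolute value at most $\disc(\Pi_{\bi^*})$, which is at most
$\delta^q\le2^{-q}$ by Theorem~\ref{thm:dec}. Since $|\cA^\perp|=2^{q-f}$,
\[
\Pr[\cT_2\text{ accepts}]\le2^{f-q}+2^{-q}\le2^{f-q+1}.
\]

Now let $I$ be an independent set. Each of its vertices prescribes the values
$\Pi_{\bi}(x_{\bi})=(-1)^{A(\bi)}$. By~\eqref{eq:edge}, the values prescribed
within any one class $x+K_x$ of any one table agree with the folding rule. So
they extend to a proof, and this proof is accepted on every outcome that
occurs in $I$. Each outcome occurs in $I$ with only one array $A$,
by~\eqref{eq:edge} with $z=0$. As
$\lceil2^L\Pr[\tau]\rceil\le2^{L+1}\Pr[\tau]$, we get
$|I|\le2^{L+1}\cdot2^{f-q+1}$. The lemma follows from~\eqref{eq:N}.
\end{proof}

It remains to choose the parameters.

\begin{proposition}\label{prop:graph}
Fix $d\ge1$. Given a 3SAT formula of size $n$, let $k=\lceil\log n\rceil^2$. In
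deterministic time $2^{O(k^{d+5})}$ one can construct a graph $G$ on $N$
vertices, with $k^{d+5}\le\log N\le2k^{d+5}$, such that the following hold.
\begin{itemize}
\item YES Case: If the formula is satisfiable, then $\chi(G)\le2^{k^2}$.
\item NO Case: If the formula is unsatisfiable, then
$\alpha(G)\le2^{2-k^{d+1}}N$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:lin} with
\[
M=8^{20d(2d+4)},\qquad t=\Bigl\lfloor\frac{\log_8k}{10d}\Bigr\rfloor,
\]
and set $\theta=8^{-t}$ and $\eps=M^{-t}$. Note that $M$ is a constant. For
large $n$ we have $t\ge(\log_8k)/(20d)$, and hence
\[
\eps\le k^{-(2d+4)},\qquad \theta\ge k^{-1/(10d)},\qquad a=O(\log k),\qquad
\log(a|E|)=O(\log k\cdot\log n)\le k .
\]
By~\eqref{eq:par}, $ar=O(k^{1/(5d)}\log^4k)\le k^{1/d}/2$. A tree of depth $d$
thus has at most $2(ar)^d\le k$ nodes, and at most $k$ slots.

The $q$ queries of an outcome have $q$ trees each. They contain at most
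$q^2k=k^{2d+3}\le1/(2\eps)$ equations, as Lemma~\ref{lem:c2} requires.

Next we count the random choices. The seed of one tree consists of at most $k$
variables. One full set of shares for that tree consists of at most $k$ node
bits, at most $k$ masks, and at most $k$ choices of an equation (with a
position where one is needed). An outcome is therefore determined by at most
$q(k+3k^2)\le4k^{d+3}$ successive choices. Each has conditional probability at
least $1/(a|E|)\ge2^{-k}$. So we may take $L=k^{d+5}$.

The bounds on $\log N$ follow from~\eqref{eq:N}. The two cases follow from
Lemmas~\ref{lem:c2} and~\ref{lem:s2}, since $(L+1)2^f\le2^{k^2}$ for large $k$.
The outcomes and their probabilities can be listed in time $2^{O(L)}$, and
\eqref{eq:edge} is tested by linear algebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Apply Proposition~\ref{prop:graph} with $d\ge6/\gamma$. In the YES case,
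$\log\chi(G)\le k^2\le(\log N)^{2/(d+5)}\le(\log N)^\gamma$. In the NO case we
use $\log N\le k^{d+6}$ to get
\[
\log\frac{N}{\alpha(G)}\ge k^d\ge(\log N)^{d/(d+6)}\ge(\log N)^{1-\gamma}.
\qedhere
\]
\end{proof}

\section{Hardness of Chromatic Number and Clique}\label{sec:prod}

We now apply the randomized graph product of~\cite{BS,FK}. The argument is
standard, and we include it to track the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d\ge2/\gamma$. Let $G_0$ be the graph of Proposition~\ref{prop:graph}, and
let $N_0$ be its number of vertices. Put
\[
s=k^{d+4},\qquad N=2^{sk^d}=2^{k^{2d+4}}.
\]
The vertices of $G$ are $N$ independent random $s$-tuples of vertices of $G_0$,
where repeated tuples count as different vertices. The entries of a tuple are
independent. Each is drawn with $\lceil\log N_0\rceil$ random bits, in such a
way that no vertex has probability more than $2/N_0$. Two tuples are adjacent
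if they are adjacent in $G_0$ in at least one coordinate.

In the YES case, color a tuple by the list of the colors of its entries. This
gives $\chi(G)\le2^{sk^2}=2^{k^{d+6}}$ for every choice of the tuples.

In the NO case, the tuples of an independent set of $G$ lie in a product
$I_1\times\dots\times I_s$ of independent sets of $G_0$. There are at most
$2^{sN_0}$ such products. A random tuple lies in a given product with
probability at most $(2^{3-k^{d+1}})^s\le1/N$. So the product contains $m$ or
more of the tuples with probability at most
$\binom NmN^{-m}\le1/m!\le2^{1-m}$. Take $m=sN_0+3$ and apply a union bound.
With probability at least $3/4$,
\[
\alpha(G)\le sN_0+2\le2^{k^{d+6}}.
\]

Finally, $k^{d+6}=(\log N)^{1/2+2/(d+2)}\le(\log N)^{1/2+\gamma}$, and the
running time is polynomial in $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} with $\gamma/2$, and let
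$g=2^{(\log N)^{1/2+\gamma/2}}$. Since $\alpha(G)\chi(G)\ge N$, the YES case has
$\chi\le g$ and $\alpha\ge N/g$. The NO case has, with probability at least
$3/4$, $\chi\ge N/g$ and $\alpha\le g$. Both parameters have a gap of $N/g^2$,
which exceeds $N/2^{(\log N)^{1/2+\gamma}}$ for large $N$. For the clique
number, pass to the complement of $G$.

An approximation algorithm would thus give a quasi-polynomial time procedure
that accepts every satisfiable formula and rejects every unsatisfiable one
with probability at least $3/4$. A rejection certifies unsatisfiability. By
repetition and self-reduction, the same procedure finds a satisfying
assignment with high probability when one exists. Running both until one gives
a certificate decides 3SAT with zero error.
\end{proof}

\section{Decoupling for Folded Functions}\label{sec:dec}

\noindent\textbf{Theorem~\ref{thm:dec} (restated).}
\emph{Suppose that $E$ is $\theta$-far, and let $\kappa,\delta,r$ be as
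in~\eqref{eq:par}. Then for all $j,w\ge0$, every folded function
$\Phi:T_j^w\to[-1,1]$ satisfies $\disc(\Phi)\le\delta^w$.}

\medskip
The proof is by induction on $j$, for all $w$ at once. The case $w=0$ is
trivial, so let $w\ge1$. If $j=0$, then $C_0$ is a constant and $\Phi$ has mean
zero, so $\disc(\Phi)=0$. From now on let $j\ge1$, and assume the theorem for
depth $j-1$.

\paragraph{Removing the top level.}
The roots of the forest have $m=wr$ slots in total. We index them by $[m]$, and
write the seed as $\rho=(v,\rho')$, where $v=(v_i)_{i\in[m]}$ and
$\rho'=(\rho_i)_{i\in[m]}$. Then $\rho'$ and $y_0,\dots,y_{j-1}$ are exactly a
seed and shares for a forest in $T_{j-1}^m$. They are independent of $v$ and of
the last share, which we now call $y$.

For $x\in T_{j-1}^m$, let $y\circ x\in T_j^w$ be the forest built from $y$ by
attaching $x_i$, with its root bit masked, at position $p_i$ of slot $i$. Thus
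\[
\Comb(\rho;y_0,\dots,y_{j-1},y)=y\circ\Comb(\rho';y_0,\dots,y_{j-1}).
\]
Let $y'$ be a second copy of the last share, independent of $y$ given $v$, and
define
\[
H(x)=\Phi(y\circ x)\,\Phi(y'\circ x),\qquad x\in T_{j-1}^m .
\]
The function $H$ depends on $y$ and $y'$, but not on $\rho'$.

Fix $\rho$ and functions $C_0,\dots,C_j$ as in Definition~\ref{def:disc}, and
write $y_{<j}=(y_0,\dots,y_{j-1})$. The function $C_j$ does not depend on $y$.
By Cauchy--Schwarz,
\begin{align*}
\Bigl|\E_{y_{<j},\,y}\Phi\prod_{h\le j}C_h\Bigr|^2
&\le\E_{y_{<j}}\Bigl(\E_y\Phi\prod_{h<j}C_h\Bigr)^2\\
&=\E_{y,y'}\ \E_{y_{<j}}\Bigl[H(\Comb(\rho';y_{<j}))
\prod_{h<j}C_h(y_{<j},y)\,C_h(y_{<j},y')\Bigr].
\end{align*}
For fixed $y$ and $y'$, the $h$-th factor of the last product is
$[-1,1]$-valued and does not depend on $y_h$. Take the maximum over the $C_h$,
average over $\rho$, and use Jensen's inequality. This gives
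\begin{equation}\label{eq:cs}
\disc(\Phi)^2\le\E_{v,y,y'}\disc(H).
\end{equation}

We identify $z\in\F^m$ with the vector that flips the roots of the trees $x_i$
with $z_i=1$. For $\beta\in\F^m$, of Hamming weight $|\beta|$, let
\[
H_\beta(x)=\E_{z\in\F^m}(-1)^{\beta\cdot z}H(x+z).
\]
Then $H=\sum_\beta H_\beta$. We bound each component in two ways.

\begin{claim}\label{clm:high}
For all $v,y,y'$ and $\beta$, we have $\disc(H_\beta)\le\delta^{|\beta|}$.
\end{claim}

\begin{proof}
Every relation of $x$ is a relation of $y\circ x$ and of $y'\circ x$. Hence $H$
is invariant, and so is $H_\beta$. Moreover $|H_\beta|\le1$, and $H_\beta$
changes sign when the root of $x_i$ is flipped for any $i$ with $\beta_i=1$. So
if the trees $x_i$ with $\beta_i=0$ are fixed, $H_\beta$ becomes a folded
function of the other $|\beta|$ trees.

In the definition of $\disc(H_\beta)$, condition on the seeds and shares of the
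trees with $\beta_i=0$. Moving the expectation over these shares outside the
maximum can only increase the value. The seeds and shares of the other trees
are independent of the conditioning, and each $C_h$ still does not depend on
their $h$-th shares. The induction hypothesis bounds each conditional value by
$\delta^{|\beta|}$.
\end{proof}

\begin{claim}\label{clm:low}
For every $\beta$, and $x$ uniform in $T_{j-1}^m$, we have
$\E_{v,y,y',x}H_\beta(x)^2\le2^{-\kappa m}$.
\end{claim}

\begin{proof}
A \emph{tag} is a tree in $T_{j-1}$ with its root bit erased. Consider the
following projection game $\cG$. The referee picks a uniform equation $e$,
independent uniform tags for its $a$ positions, and a uniform position $p$. The
left player receives $e$ and all $a$ tags, and answers with a vector in $\F^a$
that satisfies $e$. The right player receives the variable and the tag at
position $p$, and answers with a bit. They win if this bit equals coordinate
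$p$ of the left answer.

The value of $\cG$ is at most $1-\theta/a$. Indeed, fix a right strategy. Give
every variable of the system an independent uniform tag, and let $\sigma$
record the resulting answers. The variables of an equation are distinct, so
the right player's answers at the $a$ positions of $e$ are distributed as the
values of $\sigma$ there. Since $E$ is $\theta$-far, they violate $e$ with
probability at least $\theta$. In that event the left answer differs from them
in at least one position. By Theorem~\ref{thm:rao}, the value of $\cG^m$ is at
most $2^{-\kappa m}$.

We now extract a strategy for $\cG^m$ from $\Phi$. A forest in $T_j^w$ is
described by its root bits $c\in\F^w$, the bits $\xi\in(\F^a)^m$ at the
children of the roots, and the remaining data $P$. This $P$ consists of an
equation $e_i$ and $a$ tags for each $i\in[m]$, so it is a left question of
$\cG^m$. Since $\Phi$ changes sign with each root bit, we can write
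\[
\Phi(P,c,\xi)=(-1)^{c_1+\dots+c_w}\sum_{\omega\in(\F^a)^m}
\widehat\Phi_P(\omega)\,(-1)^{\omega\cdot\xi},
\qquad\sum_\omega\widehat\Phi_P(\omega)^2\le1 .
\]
Let $e_i$ have coefficient vector $\lambda$ and right-hand side $b$. The
relation of slot $i$ adds $\lambda$ to $\xi_i$ and $b$ to one root bit, and it
leaves $P$ unchanged. It multiplies the term of $\omega$ by
$(-1)^{b+\lambda\cdot\omega_i}$. By invariance, $\widehat\Phi_P(\omega)\ne0$
implies that $\omega_i$ satisfies $e_i$ for every $i$.

Let $(P,c,\xi)$ and $(P',c',\xi')$ describe $y\circ x$ and $y'\circ x$. Let $p$
and $p'$ be the lists of positions in $y$ and $y'$, and write
$\omega|_p=(\omega_{i,p_i})_{i\in[m]}\in\F^m$. Replacing $x$ by $x+z$ adds $z_i$
to $\xi_{i,p_i}$ and to $\xi'_{i,p'_i}$, and changes nothing else. Averaging
over $z$ gives
\[
H_\beta(x)=\pm\sum_{\omega|_p+\omega'|_{p'}=\beta}
\widehat\Phi_P(\omega)\,\widehat\Phi_{P'}(\omega')\,
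(-1)^{\omega\cdot\xi+\omega'\cdot\xi'},
\]
where the sign depends only on $c$ and $c'$. Given $P,P',p,p'$, the vectors
$\xi$ and $\xi'$ are independent and uniform. This is because each of their
coordinates is either the root bit of a decoy or contains its own mask. By
Parseval's identity,
\begin{equation}\label{eq:coll}
\E H_\beta(x)^2=\E_{P,P',p,p'}\ \sum_{\omega|_p+\omega'|_{p'}=\beta}
\widehat\Phi_P(\omega)^2\,\widehat\Phi_{P'}(\omega')^2 .
\end{equation}

Let $Q$ list, for each $i\in[m]$, the variable $v_i$ and the tag of $x_i$. The
pairs $(e_i,p_i)$ are uniform, and the tags of the $x_i$ and of the decoys are
independent and uniform. So $(P,Q)$ is distributed as a question pair of
$\cG^m$. Given $Q$, the pair $(P',p')$ is independent of $(P,p)$.

The left player, on question $P$, answers $\omega$ with probability
$\widehat\Phi_P(\omega)^2$. The right player, on question $Q$, samples $(P',p')$
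from its conditional distribution. He then picks $\omega'$ with probability
$\widehat\Phi_{P'}(\omega')^2$ and answers $\omega'|_{p'}+\beta$. With the
leftover probability, each player gives any allowed answer. They win with
probability at least the right-hand side of~\eqref{eq:coll}, which is therefore
at most $2^{-\kappa m}$.
\end{proof}

\begin{proof}[Completing the proof of Theorem~\ref{thm:dec}]
By~\eqref{eq:disc} and Claim~\ref{clm:split}, we have
$\disc(H_\beta)\le\E_x|H_\beta(x)|$ for uniform $x$. So Claim~\ref{clm:low} and
Cauchy--Schwarz give $\E_{v,y,y'}\disc(H_\beta)\le2^{-\kappa m/2}$. The
geometric mean of this bound and that of Claim~\ref{clm:high} is
\[
\E_{v,y,y'}\disc(H_\beta)\le2^{-\kappa m/4}\,\delta^{|\beta|/2}.
\]
We sum over $\beta$, using \eqref{eq:disc} and~\eqref{eq:cs}. Since
$1+\sqrt\delta=1+\kappa/16\le2^{\kappa/8}$,
\[
\disc(\Phi)^2\le2^{-\kappa m/4}\bigl(1+\sqrt\delta\bigr)^m\le2^{-\kappa m/8}.
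\]
Finally, $m=wr$, and $\kappa r/16\ge2\log(16/\kappa)=\log(1/\delta)$
by~\eqref{eq:par}. Hence $\disc(\Phi)\le2^{-\kappa rw/16}\le\delta^w$.
\end{proof}

\end{document}
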